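\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Kummer congruences at non-ordinary primes for Taylor coefficients of Hilbert and Hermitian modular forms and for $L$-values of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Taylor coefficients of a modular form at a CM point are eventually periodic modulo powers of an ordinary prime $p$, and this is the source of Katz's $p$-adic $L$-function. At other primes they become highly divisible by $p$ instead. We show that this divisibility comes from an explicit quotient of Gamma functions, determined by the action of Frobenius on the CM type, and that Kummer congruences reappear once it is divided out. This holds for Hilbert modular forms of integral or half-integral weight and for Hermitian modular forms of any degree, for every CM field, every CM type and all but finitely many $p$. As a consequence, we interpolate critical $L$-values of definite unitary groups of any rank, twisted by characters unramified at $p$ whose infinity type varies, with no ordinarity or splitting hypothesis.
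\end{abstract}

\section{Introduction}
\subsection{The coefficients $c(n)$ and the main results}

We will prove Kummer congruences for Taylor coefficients at CM points which need not be ordinary. The smallest example is the sequence $d(n)=1,1,-1,51,849,\dots$, which Romik \cite{Romik} obtained from the Jacobi theta constant. Scherer \cite{Scherer} proved that it eventually vanishes modulo each prime $p\equiv3\pmod 4$. The vanishing has a precise shape. For instance, the $3$-adic valuations of $d(2m)$ begin $0,0,1,2,4,4,5$, and so do those of $(8m)!/(6m)!$. We will find such a quotient of factorials for every CM field and in every rank, and describe what is left after dividing by it.

Let $K$ be a CM field with maximal real subfield $F$, let $\Sigma$ be a CM type, and let $\mathfrak h_N=\{z\in M_N(\C):(z-z^*)/2i>0\}$. A \emph{modular form} $f$ of weight $k=(k_\tau)_{\tau\in\Sigma}$ will be a holomorphic function on $\mathfrak h_N^\Sigma$ of one of two kinds.
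\begin{itemize}
\item \emph{Hilbert case.} Here $N=1$, each $k_\tau\in\frac12\Z$ is positive, and $f^2$ is a Hilbert modular form of weight $2k$ for a congruence subgroup of $\mathrm{SL}_2(\mathcal O_F)$.
\item \emph{Hermitian case.} Here each $k_\tau\geq N$ is an integer, and $f$ is a modular form with automorphy factor $\prod_\tau\det(\tau(c)z_\tau+\tau(d))^{k_\tau}$ for a congruence subgroup of $\{g\in\mathrm{GL}_{2N}(\mathcal O_K):gJg^*=J\}$, where $J=\sm0{-1}10$.
\end{itemize}
We expand $f$ at the CM point $z_0=(\tau(\zeta S))_\tau$. Here $\zeta\in K$ has $\operatorname{Im}\tau(\zeta)>0$ for $\tau\in\Sigma$, and $S$ is a diagonal matrix with totally positive entries in $F$. In the Hilbert case $S=1$.

Fix an odd prime $p\geq N$, unramified in $K$ and prime to the level, such that $\zeta$ is $p$-integral and $\zeta-\bar\zeta$ and the diagonal entries of $S$ are $p$-units. This excludes finitely many primes. Fix an isomorphism $\C\cong\C_p$, and write $\omega_p$ for the valuation. Let $A_0=\C^\Sigma/\mathcal O_K$, with coordinates $t_\tau$. Choose periods $\Omega_\tau$ such that the forms $2\pi i\Omega_\tau\,dt_\tau$ are algebraic and generate the $p$-integral differentials of $A_0$. Define a power series $\tilde f$ in matrices $w_\tau$ by
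\begin{equation}\label{eq:taylor}
\begin{gathered}
\tilde f(w)=f(z)\prod_\tau\bigl(\Omega_\tau^N\det(1-x_\tau)\bigr)^{-k_\tau},\\
z_\tau=\tau(S)\bigl(\tau(\zeta)-\bar\tau(\zeta)x_\tau\bigr)(1-x_\tau)^{-1},\qquad w_\tau=2\pi i\Omega_\tau^2x_\tau .
\end{gathered}
\end{equation}
Its coefficients are algebraic when the Fourier coefficients of $f$ are \cite{ShimuraBook}. Fix a polynomial $q$ (the basic case is $q=1$), and for $n\in\Z_{\geq0}^\Sigma$ put
\[
c(n)=q(\partial/\partial w)\prod_\tau\det(\partial/\partial w_\tau)^{n_\tau}\tilde f\,\Big|_{w=0}.
\]
For $N=1$ and $q=1$ these are all the Taylor coefficients of $f$.

Let $\sigma$ be the arithmetic Frobenius at $p$, acting on the embeddings of $K$. For $\tau\in\Sigma$, let $\tau'$ be whichever of $\sigma^{-1}\tau$, $\sigma^{-1}\bar\tau$ lies in $\Sigma$. Call $\tau$ a \emph{break} if $\sigma^{-1}\tau\notin\Sigma$, and let $B$ be the set of breaks. Put $\eps_\tau=-1$ for $\tau\in B$ and $\eps_\tau=1$ otherwise, and define a nonsingular integer matrix $H$ by
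\[
(Hm)_\tau=pm_\tau-\eps_\tau m_{\tau'}.
\]
Fix $r\in\Z_{\geq0}^\Sigma$ and write
\[
n=r+Hm,\qquad s=r+pm,\qquad
\M=\{m\in\Z^\Sigma: n\geq0,\ s_\tau\geq0\text{ for }\tau\in B\}.
\]
Every $n$ arises from some $r$, and finitely many $r$ suffice to cover an open cone around the diagonal. For $m\in\M$, our normalizing factor is the nonzero rational number
\begin{equation}\label{eq:gamma}
\gamma(m)=\prod_{\tau\in B}\frac{G_\tau(n_\tau)}{G_\tau(s_\tau)},\qquad
G_\tau(x)=\prod_{j=1}^N\Gamma(x+j)\,\Gamma(x+k_\tau-N+j).
\end{equation}

The interpolating function can have poles where $G_\tau(s_\tau)$ does. We therefore work on the compact sets
\[
X_h=\{m\in\Z_p^\Sigma:|2s_\tau+j|_p\geq p^{-h}j^{-2}\text{ for all }\tau\in B\text{ and all integers }j\geq1\},\qquad h\geq1 .
\]
The complement of $X_h$ has measure $O(p^{-h})$, and every $m\in\M$ lies in some $X_h$.

Finally, the cycles of $\tau\mapsto\tau'$ correspond to the primes of $F$ above $p$. Call a cycle \emph{ordinary} if it has no break. This means that the prime splits in $K$ and that $\Sigma$ satisfies Katz's ordinarity condition there. Let $\mu(m)$ be the least $m_\tau$ with $\tau$ on an ordinary cycle, and put $\mu(m)=\infty$ if no cycle is ordinary.

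\begin{theorem}\label{thm:main}
There are constants $C,\kappa>0$, an integer $Q\geq1$ independent of $r$, and a function $L_p:\bigcup_hX_h\to\C_p$ with the following properties, for every $h\geq1$.
\begin{itemize}
\item[(i)] For $m,m'\in X_h$,
\[
|L_p(m)|_p\leq p^{Ch},\qquad |L_p(m)-L_p(m')|_p\leq p^{Ch}\,|m-m'|_p .
\]
\item[(ii)] For $m\in\M\cap X_h\cap Q\Z^\Sigma$,
\[
\left|\frac{c(n)}{\gamma(m)}-L_p(m)\right|_p\leq p^{Ch-\kappa\mu(m)} .
\]
In particular, $c(n)=\gamma(m)L_p(m)$ if no cycle is ordinary.
\item[(iii)] If no cycle is ordinary, $m\in\M\cap Qp^e\Z^\Sigma$, and all $|m_\tau|\leq p^{2e}$, then
\[
\frac{c(r+Hm)}{\gamma(m)}\equiv c(r)\pmod{p^{e-C}} .
\]
\end{itemize}
\end{theorem}

If $B$ is empty, then $\gamma=1$ and $X_h=\Z_p^\Sigma$, and the theorem is the known eventual periodicity modulo powers of $p$. For Romik's sequence, $k=\frac12$ and $c(2n)=(-2)^nc(0)d(n)$ for a suitable $\Omega$. If $p\equiv3\pmod4$ and $r=0$, then $H=p+1$ and $\gamma(m)=4^{-m}(2pm+2m)!/(2pm)!$.

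Our second result is about $L$-values. Let $U=\{g:gS^{-1}g^*=S^{-1}\}$, a totally definite unitary group over $F$. Let $\pi$ be an automorphic representation of $U$ whose component at $\tau\in\Sigma$ has highest weight $\lambda_{\tau,1}\geq\dots\geq\lambda_{\tau,N}\geq0$, for the embedding in $\mathrm{GL}_N(\C)$ given by $\tau$. Let $\chi$ be an id\`ele class character of $K$ with $\chi_\tau(z)=z^k$ for all $\tau\in\Sigma$. Let $T$ be a finite set of finite places of $F$, outside which $K/F$ and $\chi$ are unramified, $S$ is unimodular, and $\pi_v$ has a $U(\mathcal O_v)$-fixed vector.

For $n$ in a subgroup of finite index in $\Z^\Sigma$, choose everywhere unramified automorphic characters $\psi_n$ of $U(1)$ with $\psi_{n,\tau}(z)=z^{n_\tau}$ and $\psi_{n+n'}=\psi_n\psi_{n'}$. Then $\chi_n(x)=\chi(x)\psi_n(x/\bar x)$ has infinity type $z^{k+n_\tau}\bar z^{-n_\tau}$. With $r=0$ and $n=Hm$, put
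\[
\Lambda(m)=L^T\Bigl(\frac{1-N}2,\pi\times\chi_n\Bigr)
\prod_{\tau\in\Sigma}\frac{\prod_{j=1}^N\Gamma(k+n_\tau+\lambda_{\tau,j}-j+1)}{(2\pi\Omega_\tau^2)^{Nn_\tau}} .
\]
Here $L^T$ is the standard $L$-function without its factors at $T$ and at infinity. The value is critical, and it is central when $k=N$.

\begin{theorem}\label{thm:L}
Suppose that $k\geq N$ and $(F,k)\neq(\Q,N+1)$. Let $p\geq N$ be an odd prime, unramified in $K$ and lying below no place of $T$. Then Theorem \ref{thm:main} holds with $r=0$, all $k_\tau=k$, and $\Lambda(m)$ in place of $c(Hm)$.
\end{theorem}

For $N=1$ this is an analogue, for arbitrary CM types, of Katz's $p$-adic $L$-function in the anticyclotomic directions. We do not vary $k$, we do not treat characters ramified at $p$, and we do not compute the Euler factors belonging to ordinary cycles.

\subsection{Taylor coefficients and $p$-adic $L$-functions}

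Scherer \cite{Scherer} asked for general statements about the periodicity of Taylor coefficients. Over $\Q$, periodicity at split primes in half-integral weight was treated in \cite{GMR}. Divisibility at non-split primes was proved in \cite{LS} for integral weight and in \cite{KM} for Romik's sequence. These last results give lower bounds for valuations. As Andreatta and Iovita point out \cite{AI}, the growth of the valuations rules out any direct interpolation.

For ordinary CM types, Katz \cite{Katz} interpolated Hecke $L$-values. The constructions of \cite{BDP} for cusp forms and of \cite{EHLS} for unitary groups also require the primes above $p$ to split in $K/F$. For $K$ imaginary quadratic and $p$ non-split, there are constructions in rank at most two \cite{Kriz,AI,FW,BKNO}. That of \cite{AI} uses characters which are sufficiently ramified at $p$. In \cite{BKNO} each $L$-value is divided by a local period defined through a dual exponential map.

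Kings and Sprang \cite{KS} recently interpolated Hecke $L$-values for arbitrary CM types, at infinity types supported on $\Sigma$. They note that families in which the $\Sigma$- and $\bar\Sigma$-parts both vary seem out of reach of their methods. The family $\chi_n$ is of this kind. Differential operators on $\mu$-ordinary loci are interpolated in \cite{GHH}. We know of no earlier interpolation of the values $\Lambda(m)$ for a non-ordinary CM type when $F\neq\Q$ or $N>2$.

Our proof borrows several ideas. For $F=\Q$ and $N=1$, the matrix in the next subsection gives, at an inert prime, the period map of Gross and Hopkins \cite{GH}. Writing a coefficient as the trace of an operator is Dwork's method \cite{Dwork}, and letting the exponents in such an operator vary $p$-adically is the idea of \cite{Boyarsky}.

\subsection{An auxiliary matrix and its recurrence}\label{sec:matrix}

Let $W=W(\overline{\mathbb F}_p)\subset\C_p$. A point $z$ determines an abelian variety $A_z$. In the Hilbert case its lattice is the image of the row vectors $\lambda\in\mathcal O_F^2$ under $\lambda\mapsto(\tau(\lambda)\binom{z_\tau}1)_\tau$. In the Hermitian case it is the image of $\mathcal O_K^{2N}$ under $\lambda\mapsto(\tau(\lambda)\binom{z_\tau}1,\bar\tau(\lambda)\binom{z_\tau^T}1)_\tau$. We may take the level to be at least $3$. With their endomorphisms, polarizations and level structures, the $A_z$ then form a component of a moduli scheme which is smooth over $W$. The $\tau$-part of $H^1(A_z,\C)$ is the space of columns $\C^{2N}$, and its Hodge subspace is spanned by the columns of $\binom{z_\tau}1$.

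Put $A=A_{z_0}$. In the Hilbert case $A$ is isogenous to $A_0$, with degree prime to $p$. In the Hermitian case the map
\begin{equation}\label{eq:split}
(\lambda_1,\lambda_2)\longmapsto(\lambda_1\zeta S+\lambda_2,\ \lambda_1\bar\zeta S+\lambda_2)
\end{equation}
is unimodular at $p$. So $A$ is likewise isogenous to $A_0^N\times A_0^N$, with $K$ acting on the second factor through conjugation. Since $p$ is unramified, the reduction of $A_0$ has a unique $\mathcal O_K$-equivariant lifting, by Grothendieck--Messing theory. Hence $A_0$ and $A$ are defined over $W$.

Let $M=H^1_{\mathrm{dR}}(A/W)$, with Frobenius $\varphi$, and let $\rho$ be an embedding of $K$. In the Hilbert case, let $M_\rho^+$ and $M_\rho^-$ be the eigenlines for $\rho$ and $\bar\rho$. In the Hermitian case, let them be the $\rho$-eigenspaces of the two factors. Put $\mathfrak u_\rho=\operatorname{Hom}(M^+_\rho,M^-_\rho)$, viewed inside the Lie algebra of the group which preserves the endomorphisms and the polarization. An element of this group is a family of block matrices acting on the spaces $M_\tau^+\oplus M_\tau^-$, $\tau\in\Sigma$. In these terms $\mathfrak u_\tau$ is the lower left block and $\mathfrak u_{\bar\tau}$ is the upper right block.

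Put $\sg(\rho)=1$ for $\rho\in\Sigma$ and $\sg(\rho)=-1$ otherwise. The Hodge filtration contains $M_\rho^+$ in the first case and $M_\rho^-$ in the second. Therefore
\begin{equation}\label{eq:ad}
\operatorname{Ad}\varphi\,(\mathfrak u_\rho)=p^{-\sg(\rho)}\mathfrak u_{\sigma\rho}.
\end{equation}

\begin{theorem}[{Faltings \cite[\S7]{Faltings}; see \cite[\S1.5 and Prop.~2.3.5]{Kisin}}]\label{thm:faltings}
Let $u=(u_\tau)$ be matrix coordinates on $\bigoplus_{\tau\in\Sigma}\mathfrak u_\tau$. Give $W[[u]]$ the Frobenius $u\mapsto u^{(p)}$ which raises each entry to the $p$th power. The completed local ring of the moduli scheme at the reduction of $A$ can be identified with $W[[u]]$ in such a way that $A$ is the point $u=0$, and the universal de Rham cohomology is $M\otimes W[[u]]$, with constant Hodge filtration and with Frobenius $\exp(-u)\circ(\varphi\otimes\varphi)$.
\end{theorem}

Let $P(u)$, with $P(0)=1$, be the formal trivialization of the Gauss--Manin connection on this module. It carries the Frobenius to $\varphi\otimes\varphi$, since two horizontal maps which agree at $u=0$ are equal. This gives the recurrence $P=\operatorname{Ad}\varphi(P)\exp(u)$, and hence
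\begin{equation}\label{eq:product}
P=\cdots g_2g_1g_0,\qquad g_j=\exp\bigl((\operatorname{Ad}\varphi)^ju\bigr).
\end{equation}
In block $\tau$ we have $g_0=\sm10{u_\tau}1$, and by \eqref{eq:ad}
\begin{equation}\label{eq:g1}
g_1=\sm10{t_\tau(u)}1\ \ (\tau\notin B),\qquad g_1=\sm1{t_\tau(u)^T}01\ \ (\tau\in B),\qquad
t_\tau(u)=\frac{\iota_\tau(u_{\tau'}^{(p)})}p .
\end{equation}
Here $\iota_\tau$ has the form $x\mapsto a_1xa_2$ or $x\mapsto a_1x^Ta_2$, with $a_1,a_2\in\mathrm{GL}_N(W)$.

\subsection{Structure of the paper}
Section \ref{sec:formula} uses \eqref{eq:product} to write $c(n)$ as a sum of traces. In Section \ref{sec:interp} we divide the operators in these traces by $\gamma(m)$ and let $m$ vary $p$-adically, which proves Theorem \ref{thm:main}. Section \ref{sec:L} applies the result to Eisenstein series and proves Theorem \ref{thm:L}.

Throughout, $C$ denotes a large positive constant and $\kappa$ a small one. They may change from line to line, but they never depend on $h$, on $m$, or on a summation index. We put $\theta=1/(p-1)$ and use Legendre's estimate
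\begin{equation}\label{eq:legendre}
\theta j-1-\log_p(j+1)\leq\omega_p(j!)\leq\theta j .
\end{equation}

\section{A formula for $c(n)$}\label{sec:formula}
\subsection{The matrix $P$ on a polydisc}

The entries of $g_j-1$ are homogeneous of degree $p^j$, with denominators dividing $p^j$. So $P$ converges on the open unit polydisc, and each of its blocks has determinant $1$. Let $\binom{\alpha_\tau}{\beta_\tau}$ be the first block column of $P$ in block $\tau$.

\begin{lemma}\label{lem:period}
After multiplying each $w_\tau$ by a $p$-adic unit, we have
\[
\tilde f(\beta\alpha^{-1})=f^\circ(u)\prod_\tau\det(\alpha_\tau)^{k_\tau},
\]
where $f^\circ$ converges on the open unit polydisc.
\end{lemma}

\begin{proof}
A polarization of $A_0$ of degree prime to $p$ has de Rham class $2\pi i\sum_\tau\tau(a)\,dt_\tau\wedge d\bar t_\tau$, for a $p$-unit $a\in K$. This class is a perfect pairing at $p$. Hence $\Omega_\tau^{-1}d\bar t_\tau$ generates the integral $\bar\tau$-eigenline. Up to scalar units, $M_\tau^+$ and $M_\tau^-$ therefore have the bases
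\[
e^+=2\pi i\Omega_\tau\binom{\tau(\zeta S)}1,\qquad e^-=-\Omega_\tau^{-1}\binom{\bar\tau(\zeta S)}1 .
\]
Extend them horizontally. By \eqref{eq:taylor}, $e^++e^-w_\tau=2\pi i\Omega_\tau\binom{z_\tau}1(1-x_\tau)$. So in integral weight, $f$ is the algebraic section
\[
\tilde f(w)\bigotimes_\tau\Bigl(\textstyle\bigwedge^N(e^++e^-w_\tau)\Bigr)^{k_\tau}.
\]
In Theorem \ref{thm:faltings}, the Hodge bundle has the constant basis $e^+$, and $P$ carries it to $e^+\alpha_\tau+e^-\beta_\tau$. The coefficient $f^\circ$ of the section in this basis is analytic on the residue polydisc. This proves the lemma in integral weight.

In half-integral weight, apply the result to $f^2$, whose divisor is even. The Tate algebra of a closed polydisc over $\C_p$ is factorial, and its units are squares because $p$ is odd. So $(f^2)^\circ$ has a square root on every closed polydisc of radius less than $1$.
\end{proof}

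The rescaling changes $q$, and multiplies $c(n)$ by a factor $\prod b_\tau^{n_\tau}$ with units $b_\tau$. Such factors are dealt with in Section \ref{sec:ii}, so we ignore it for now.

For each embedding $\rho$ put $y_\rho=\sum_{j\geq0}\sg(\sigma^j\rho)p^{-j-1}$. Then $y_{\bar\rho}=-y_\rho$ and $y_{\sigma\rho}=py_\rho-\sg(\rho)$. For $\tau\in\Sigma$ we get
\begin{equation}\label{eq:y}
y_\tau>0,\qquad py_{\tau'}-\eps_\tau y_\tau=1 .
\end{equation}
On the polydisc $\omega_p(u_\tau)\geq y_\tau$, only two factors in \eqref{eq:product} are large.

\begin{lemma}\label{lem:small}
Let $\binom{\alpha'_\tau}{\beta'_\tau}$ be the first block column of $g_1^{-1}P$, and let $u^*=\beta'\alpha'^{-1}$. Then $u-u^*$ has no terms of degree less than $2$. For some $\kappa>0$, on the polydisc $\omega_p(u_\tau)\geq y_\tau-\kappa$,
\[
\omega_p(\alpha'_\tau-1)\geq\tfrac12,\qquad\omega_p(u_\tau-u^*_\tau)\geq y_\tau+\tfrac12 .
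\]
\end{lemma}

\begin{proof}
First use the Gauss valuation with $\omega_p(u_\tau)=y_\tau$. Give a matrix $\sm abcd$ in block $\tau$ the weight $\min(\omega_p(a),\omega_p(b)+y_\tau,\omega_p(c)-y_\tau,\omega_p(d))$. The weight of a product is at least the sum of the weights. By \eqref{eq:ad}, the part of $g_j-1$ which comes from $u_\tau$ has weight at least
\[
p^jy_\tau-\sum_{l<j}\sg(\sigma^l\tau)-y_{\sigma^j\tau}=\sum_{l<j}\sg(\sigma^l\tau)\,(p^{j-1-l}-1).
\]
This is $0$ for $j\leq1$. For $j\geq2$ it is at least $1$, because $\sg(\tau)=1$. So $g_1^{-1}P=g_1^{-1}(\cdots g_3g_2)g_1\cdot g_0$ differs from $g_0$ by a matrix of weight at least $1$, with no terms of degree less than $2$. This gives both inequalities for $\kappa=0$, with $1$ in place of $\frac12$. Gauss valuations are continuous in the radii, and the lemma follows.
\end{proof}

\subsection{Polynomials in a matrix}

The following facts are classical (see \cite[Ch.~XI--XII]{FK}). Let $\PP$ be the ring of polynomials in an $N\times N$ matrix $\xi$. Put $\Delta=\det\xi$ and $\QQ=\PP[\Delta^{-1}]$, and pair polynomials with power series by $\langle v,\rho\rangle=v(\partial)\rho(0)$.

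We have $\QQ=\bigoplus_\lambda\QQ_\lambda$, where $\lambda_1\geq\dots\geq\lambda_N$ are integers and $\QQ_\lambda$ consists of the matrix coefficients of the representation of $\mathrm{GL}_N$ with highest weight $\lambda$. Write $v_\lambda$ for the components of $v$. Elements of $\QQ_\lambda$ have degree $\sum\lambda_j$, and they are polynomials exactly when $\lambda_N\geq0$. Multiplication by $\Delta$ adds $1$ to every $\lambda_j$. The substitution $\xi\mapsto\xi^{-T}$ sends $\lambda$ to $(-\lambda_N,\dots,-\lambda_1)$. Distinct polynomial components are orthogonal, so
\begin{equation}\label{eq:haar}
\langle\Delta^n,\rho\rangle=\langle\Delta^n,\Delta^n\rangle\int_{U(N)}\rho(g)\det(g)^{-n}\,dg
\end{equation}
for complex $\rho$ holomorphic near the closed unit ball.

Define the rational function
\[
[x]_\lambda=\prod_{j=1}^N\frac{\Gamma(x+j)}{\Gamma(x+j-\lambda_j)} .
\]
Write $e^{\tr(t^Tu)}=\sum_{\lambda_N\geq0}K_\lambda(t,u)$, with $K_\lambda\in\QQ_\lambda\otimes\QQ_\lambda$. Cauchy's identity for Schur functions says that
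\begin{equation}\label{eq:cauchy}
\det(1+t^Tu)^x=\sum_{\lambda_N\geq0}[x]_\lambda K_\lambda(t,u).
\end{equation}
Comparing it with Taylor's formula for $\det(\xi+t)^n$ gives
\begin{equation}\label{eq:cayley}
v(\partial)\Delta^n=[n]_\lambda\,v(\xi^{-T})\Delta^n\qquad(v\in\QQ_\lambda,\ \lambda_N\geq0).
\end{equation}
In particular, $\langle\Delta^n,\Delta^n\rangle=\prod_j\Gamma(n+j)/\Gamma(j)$.

\subsection{The trace formula}

We now take one matrix $\xi_\tau$ for each $\tau\in\Sigma$. For a multi-index $l$ in all their entries, let $l_\tau$ be the degree of $\xi^l$ in block $\tau$, and let $\deg l=\sum l_\tau$. We define three operators on polynomials.

The first is Dwork's operator $\Psi$, which sends $\xi^{pl}$ to $\xi^l$ and kills the other monomials. The second is
\[
\Theta(\xi^l)=\frac{(pl)!}{(-p)^{\deg l}\,l!}\,\xi^l .
\]
For the third, let $\iota_\tau^*$ be the adjoint of $\iota_\tau$ for the form $\tr(t^Tu)$, and put $v^\tau(\xi)=v(\eps_\tau\iota_\tau^*\xi)$. Let $A_n$ be the tensor product of the maps which send a polynomial $v$ in $\xi_{\tau'}$ to the following polynomial in $\xi_\tau$:
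\[
\Delta^{n_\tau}v^\tau\quad(\tau\notin B),\qquad
\Delta^{n_\tau}\sum_\lambda[n_\tau]_\lambda[n_\tau+k_\tau-N]_\lambda\,(v^\tau)_\lambda(\xi^{-T})\quad(\tau\in B).
\]

\begin{theorem}\label{thm:trace}
There are constants $c_{ia}\in\C_p$, indexed by pairs of multi-indices, such that for every $n\geq0$
\begin{equation}\label{eq:trace}
c(n)=\sum_{i,a}c_{ia}\operatorname{Tr}\bigl(\Theta\,\Psi\,\partial^a\xi^iA_n\bigr).
\end{equation}
They vanish unless $\deg a\geq2\deg i-C$. With $R=\deg i+\deg a$, they satisfy
\begin{equation}\label{eq:cia}
\omega_p(c_{ia})\geq\kappa R-C-\sum_\tau\bigl(a_\tau y_\tau+i_\tau(\theta-y_\tau)\bigr).
\end{equation}
\end{theorem}

Here the trace is the sum of the diagonal entries in the monomial basis. The entry at $\xi^l$ vanishes unless $H(l_\tau)_\tau=Nn+(i_\tau-a_\tau)_\tau$. So each trace is taken on one finite-dimensional homogeneous piece. Adding the coordinates of this equation gives $\deg a-\deg i\leq N\sum n_\tau$, so the sum \eqref{eq:trace} is finite.

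\begin{proof}
\emph{Step 1: inverting the period map.} For a formal map $w=u+(\text{terms of degree}\geq2)$, define $w_*\rho$ by $(w_*\rho)(w(u))\operatorname{Jac}(w)=\rho(u)$. Abhyankar's inversion formula \cite[Ch.~III]{BCW} states that
\begin{equation}\label{eq:abhyankar}
w_*\rho=\sum_i\frac1{i!}\,\partial^i\bigl((u-w)^i\rho\bigr).
\end{equation}

Let $x$ be a second set of variables, and put $t=t_\tau(x)$ as in \eqref{eq:g1}. Define
\[
\begin{aligned}
w_\tau(u,x)&=u_\tau^*+t, &\mathfrak j_\tau(u,x)&=1&&(\tau\notin B),\\
w_\tau(u,x)&=u^*_\tau(1+t^Tu_\tau^*)^{-1},\quad &\mathfrak j_\tau(u,x)&=\det(1+t^Tu^*_\tau)\quad&&(\tau\in B).
\end{aligned}
\]
Then $\beta\alpha^{-1}=w(u,u)$ and $\det\alpha_\tau=\mathfrak j_\tau(u,u)\det\alpha'_\tau$.

If $P=\sm\alpha{\alpha_2}\beta{\beta_2}$ in a block, and $\vartheta$ is the lower left block of $P^{-1}dP$, then
\[
d(\beta\alpha^{-1})=(\beta_2-\beta\alpha^{-1}\alpha_2)\,\vartheta\,\alpha^{-1}.
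\]
The first factor has determinant $1/\det\alpha$. Hence $\operatorname{Jac}(\beta\alpha^{-1})=\mathfrak d\prod_\tau\det(\alpha_\tau)^{-2N}$, where $\mathfrak d$ converges on the open unit polydisc. By Lemma \ref{lem:period},
\[
\tilde f=w(u,u)_*\Bigl(f_1\prod_\tau\mathfrak j_\tau(u,u)^{k_\tau-2N}\Bigr),\qquad
f_1=f^\circ\mathfrak d\prod_\tau\det(\alpha'_\tau)^{k_\tau-2N}.
\]
Since $k_\tau\in\Z_p$, the series $f_1$ converges on the polydisc of Lemma \ref{lem:small}.

Now treat $x$ as a parameter, and consider the operator
\[
\mathcal T(x)\rho=w(\cdot,x)_*\Bigl(f_1\rho\prod_\tau\mathfrak j_\tau(\cdot,x)^{k_\tau-2N}\Bigr)=\sum_lx^l\,\mathcal T_l\rho .
\]
In \eqref{eq:abhyankar} the parameter stands to the right of all derivatives. Therefore $\tilde f=\sum_l\mathcal T_l(u^l)$. Push-forward respects composition, so $\mathcal T(x)=E(x)\mathcal S$, where $\mathcal S\rho=(u^*)_*(f_1\rho)$ and $E(x)$ acts in block $\tau$ by
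\begin{equation}\label{eq:E}
\rho\mapsto\rho(w-t)\quad(\tau\notin B),\qquad
\rho\mapsto\det(1-t^Tw)^{-k_\tau}\rho\bigl(w(1-t^Tw)^{-1}\bigr)\quad(\tau\in B).
\end{equation}
By \eqref{eq:abhyankar}, $\mathcal S=\sum c_{ia}\partial^iu^a$, where $c_{ia}$ is the coefficient of $u^a$ in $(u-u^*)^if_1/i!$. These constants have the two stated properties, by Lemma \ref{lem:small} and \eqref{eq:legendre}.

\emph{Step 2: the polynomial $q$.} By \eqref{eq:E}, $E(x)^{-1}q(\partial)E(x)$ is a finite sum $\sum_lx^lD_l$, where the $D_l$ are differential operators with polynomial coefficients. Replace $\mathcal S$ by $\sum_lD_l\mathcal Su^l$. When this is rewritten as $\sum c_{ia}\partial^iu^a$, the indices shift by bounded amounts and the commutation relations contribute only integers. So both properties of the $c_{ia}$ persist. Writing $E(x)=\sum_lx^{pl}E_l$, we now have
\[
c(n)=\sum_l\bigl\langle\Delta^n,E_l\,\mathcal S(u^{pl})\bigr\rangle,\qquad\Delta^n=\prod_\tau\det(\xi_\tau)^{n_\tau}.
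\]

\emph{Step 3: transposing.} Work in one block. If $\tau\notin B$, then $\langle\Delta^n,E\rho\rangle=\langle\Delta^ne^{-\tr(t^T\xi)},\rho\rangle$. If $\tau\in B$, we claim that
\[
\langle\Delta^n,E\rho\rangle=\bigl\langle\Delta^n,\det(1+t^Tu)^{n+k-N}\rho\bigr\rangle .
\]
It is enough to check this for polynomials $\rho$ and small complex $t$. Haar measure on $U(N)$ is a multiple of the holomorphic form $dw/\det(w)^N$. In \eqref{eq:haar}, substitute $w=u(1+t^Tu)^{-1}$. The Jacobian is $\det(1+t^Tu)^{-2N}$, and the new cycle is homologous to $U(N)$. This proves the claim.

By \eqref{eq:cauchy} and \eqref{eq:cayley}, the right side of the claim is the pairing of $\rho$ with
\[
\Delta^n\sum_\lambda[n]_\lambda[n+k-N]_\lambda K_\lambda(t,\xi^{-T}).
\]
Now put $t=\iota_\tau(x_{\tau'}^{(p)})/p$ and take the coefficient of $x^{pl}$. Over all blocks together, we obtain
\[
\langle\Delta^n,E_l\rho\rangle=\frac{\langle A_n(\xi^l),\rho\rangle}{(-p)^{\deg l}\,l!} .
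\]
Finally, $\langle v,\partial^iu^{a+pl}\rangle$ is $(pl)!$ times the coefficient of $\xi^{pl}$ in $\partial^a(\xi^iv)$. This gives \eqref{eq:trace}.
\end{proof}

\section{The $p$-adic behavior of $c(n)$}\label{sec:interp}
\subsection{Estimates in one block}

For a function $\phi$ from $X_h$ to a $p$-adic normed space, let $\|\phi\|_h$ be the larger of its supremum norm and its Lipschitz constant. This norm is submultiplicative. If $\ell$ is an affine function with coefficients in $\Z_p$, then
\begin{equation}\label{eq:binomial}
\Bigl\|\binom\ell j\Bigr\|_h\leq j+1,
\end{equation}
because $\binom{x+d}j-\binom xj=\sum_{l=1}^j\frac dl\binom{d-1}{l-1}\binom x{j-l}$.

\begin{lemma}\label{lem:mult}
Let $\tau\in B$, and suppose that all $|\lambda_j|\leq D$. Then
\[
\bigl\|[s_\tau]_\lambda[s_\tau+k_\tau-N]_\lambda\bigr\|_h\leq p^{Ch}(D+2)^C\,p^{-2\theta\sum\lambda_j}.
\]
\end{lemma}

\begin{proof}
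There are $2N$ quotients of Gamma functions. With $d=|\lambda_j|$, each has the form $d!\binom\ell d$ if $\lambda_j\geq0$, and is the reciprocal of such a product if $\lambda_j<0$. The factorials give the stated power of $p$, by \eqref{eq:legendre}. In view of \eqref{eq:binomial}, it remains to bound $|\binom\ell d|_p$ from below in the second case.

In that case $d!\binom\ell d=x(x+1)\cdots(x+d-1)$, where $2x-2s_\tau$ is a positive integer at most $C$. Let $x+l_0$ be the factor of least $p$-adic absolute value. Then $|x+l|_p\geq|l-l_0|_p$ for every $l$. Since $l_0!(d-1-l_0)!$ divides $d!$, we get $|\binom\ell d|_p\geq|x+l_0|_p\geq p^{-h}(C+2d)^{-2}$ on $X_h$.
\end{proof}

Give $\QQ$, with coefficients in $\C_p$, the Gauss norm, and let $\widehat\QQ$ be its completion.

\begin{lemma}\label{lem:proj}
On homogeneous polynomials of degree $D$, the map $v\mapsto v_\lambda$ has norm at most $(D+2)^C$.
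\end{lemma}

\begin{proof}
The map is defined over $\Q$, so let $v$ have integer coefficients. If $\chi_\lambda$ is the character with highest weight $\lambda$, then
\[
v_\lambda(\xi)=\chi_\lambda(1)\int_{U(N)}\chi_\lambda(g^{-1})\,v(g\xi)\,dg .
\]
The integrand is $\det(g)^{-D}$ times an integral polynomial, homogeneous of degree $ND$ in $g$. Evaluate the integral by \eqref{eq:haar}. The pairing of $\Delta^D$ with a monomial $g^l$ of degree $ND$ is a multiple of $l!$, so it has valuation at least $\theta ND-C\log(D+2)$. On the other hand, $\omega_p\langle\Delta^D,\Delta^D\rangle\leq\theta ND+C$.
\end{proof}

Let $\mathcal E$ be the set of elements $e=\Delta^{-\nu}\xi^l$, where $\nu\in\Z$ and $\xi^l$ is not divisible by $\xi_{11}\cdots\xi_{NN}$. Write $\nu(e)=\nu$, and $x^+=\max(x,0)$. Division by $\Delta$ with remainder shows that $\mathcal E$ is an orthonormal basis of $\widehat\QQ$, and that the $e$ with $\nu(e)\leq\nu$ span $\Delta^{-\nu}\PP$. We say that elements of this space have \emph{pole order at most $\nu$}.

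Fix $\tau$, and the $\tau$-blocks of $i$ and $a$. Until the end of this subsection, write $m,r,s$ for $m_\tau,r_\tau,s_\tau$. We define four operators which make sense for $p$-adic $m$.

\medskip\noindent(a) Put $B_m(v)=v^\tau$ if $\tau\notin B$, and
\[
B_m(v)=\sum_\lambda[s]_\lambda[s+k_\tau-N]_\lambda\,(v^\tau)_\lambda(\xi^{-T})\qquad\text{if }\tau\in B .
\]

\noindent(b) Put $D_m=\Delta^{-pm}\partial^a\xi^i\Delta^{pm+r}$. For $x\in\Z_p$ and a polynomial $v$, the element $\Delta^{-x}(\partial^l/l!)(\Delta^{x-\nu}v)$ is the coefficient of $\eta^l$ in
\begin{equation}\label{eq:conj}
\Delta^{-\nu}\,v(\xi+\eta)\sum_{j\geq0}\binom{x-\nu}j\Bigl(\frac{\det(\xi+\eta)-\Delta}\Delta\Bigr)^j .
\end{equation}
So for $x=m$ or $x=pm$, the operator $\Delta^{-x}(\partial^l/l!)\Delta^x$ has $\|\cdot\|_h\leq\deg l+1$, and it raises pole orders by at most $\deg l$.

\medskip\noindent(c) Write $\Delta^p=\det(\xi^{(p)})+pY$, where $Y$ has integer coefficients. For a polynomial $v$, put
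\[
\Psi_m(\Delta^{-p\nu}v)=\sum_{j\geq0}\binom{m-\nu}jp^j\,\Delta^{-\nu-j}\,\Psi(Y^jv)\in\widehat\QQ .
\]
We have $\Psi(\det(\xi^{(p)})v)=\Delta\Psi(v)$. With Pascal's rule, this shows that the sum is unchanged when $(\nu,v)$ is replaced by $(\nu+1,\Delta^pv)$. So $\Psi_m$ is well defined on $\QQ$. If $m\in\Z$, we may take $\nu=m$ to see that $\Psi_m=\Delta^{-m}\Psi\Delta^{pm}$ on $\Delta^{-pm}\PP$.

\medskip\noindent(d) In one variable, $(pl)!/((-p)^ll!)=\Gamma_p(pl)$, where $\Gamma_p$ is Morita's function. It is locally analytic \cite{Morita}, so its Mahler coefficients decrease exponentially \cite{Amice}. Thus $\Theta=\sum_l\theta_l\,\xi^l\partial^l/l!$, with $|\theta_l|_p\leq Cp^{-\kappa\deg l}$. Put
\[
\Theta_m=\sum_l\theta_l\,\xi^l\,\Delta^{-m}(\partial^l/l!)\Delta^m .
\]

Let $T_\tau(e',e)$ be the coordinate of $\Theta_m\Psi_mD_mB_m(e')$ at $e$. It is a function on $X_h$.

\begin{lemma}\label{lem:block}
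Let $e',e\in\mathcal E$ and $\delta'=\deg e'$. Then $T_\tau(e',e)=0$ unless $p\deg e=\eps_\tau\delta'+Nr+i_\tau-a_\tau$. Moreover,
\[
\|T_\tau(e',e)\|_h\leq p^{Ch}\bigl(2+a_\tau+|\delta'|+\nu(e')^+\bigr)^C\,p^{-\theta a_\tau-(1-\eps_\tau)\theta\delta'-\kappa Z^+},
\]
where $Z=\nu(e)^+-(1-\frac1p)\,\nu(e')^+-|\delta'|-a_\tau-1$.
\end{lemma}

\begin{proof}
The first assertion follows by counting degrees.

The substitutions $v\mapsto v^\tau$ and $\xi\mapsto\xi^{-T}$ are isometries, and the first preserves pole orders. The components of $(e')^\tau$ satisfy
\[
\sum_j\lambda_j=\delta',\qquad\lambda_N\geq-\nu(e')^+,\qquad\text{and hence}\qquad\lambda_1\leq\delta'+(N-1)\,\nu(e')^+ .
\]
Since $N\leq p$, the pole order of $B_m(e')$ is at most $(p-1)\nu(e')^++|\delta'|$, whether or not $\tau$ is a break. If $\tau$ is a break, apply Lemma \ref{lem:proj} to $\Delta^{\nu(e')^+}(e')^\tau$, and then Lemma \ref{lem:mult}. In both cases we get
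\[
\|B_m(e')\|_h\leq p^{Ch}\bigl(2+|\delta'|+\nu(e')^+\bigr)^Cp^{-(1-\eps_\tau)\theta\delta'}.
\]

By (b) and \eqref{eq:legendre}, $\|D_m\|_h\leq(2+a_\tau)^Cp^{-\theta a_\tau}$, and $D_m$ raises pole orders by at most $a_\tau$. The $j$th term of $\Psi_m$ has $\|\cdot\|_h\leq(j+1)p^{-j}$, and takes pole order $\nu$ to pole order at most $\lceil\nu/p\rceil+j$. The $l$th term of $\Theta_m$ has $\|\cdot\|_h\leq Cp^{-\kappa\deg l}$, and raises pole orders by at most $\deg l$. So only terms with $j+\deg l\geq Z^+$ contribute to the coordinate at $e$. Multiplying the bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (i)}

Define
\begin{equation}\label{eq:L}
L^\circ(m)=\sum_{i,a}\ \sum_{(e_\tau)\in\mathcal E^\Sigma}c_{ia}\prod_{\tau\in\Sigma}T_\tau(e_{\tau'},e_\tau).
\end{equation}
Consider a nonzero term, and put $\delta_\tau=\deg e_\tau$ and $V=\sum_\tau\nu(e_\tau)^+$. By Lemma \ref{lem:block},
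\[
(H\delta)_\tau=Nr_\tau+i_\tau-a_\tau,\qquad\text{so that}\qquad|\delta_\tau|\leq C(R+1).
\]
The large powers of $p$ in \eqref{eq:cia} and in Lemma \ref{lem:block} cancel. Indeed, by \eqref{eq:y},
\[
\sum_\tau(H\delta)_\tau(\theta-y_\tau)=\sum_\tau\delta_{\tau'}\bigl((p-\eps_\tau)\theta-1\bigr)=\sum_\tau(1-\eps_\tau)\theta\delta_{\tau'},
\]
and together with \eqref{eq:cia} this gives
\[
\omega_p(c_{ia})+\sum_\tau\bigl(\theta a_\tau+(1-\eps_\tau)\theta\delta_{\tau'}\bigr)\geq\kappa R-C .
\]

The numbers $Z$ of the various blocks add up to at least $V/p-C(R+1)$. So our term has
\[
\|\cdot\|_h\leq p^{Ch}(2+R+V)^C\,p^{-\kappa R-\kappa(V/p-C(R+1))^+}.
\]
After adjusting the constants, this is at most
\begin{equation}\label{eq:term}
p^{Ch-\kappa(R+V)} .
\end{equation}
Only finitely many nonzero terms have $R+V$ below a given bound, because $\mathcal E$ has finitely many elements of given degree and bounded pole order. Hence \eqref{eq:L} converges and $\|L^\circ\|_h\leq p^{Ch}$.

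The function $L_p$ will be the product of $L^\circ$ and a Lipschitz function on $\Z_p^\Sigma$. This proves (i).\hfill$\square$

\subsection{Proof of Theorem \ref{thm:main} (ii) and (iii)}\label{sec:ii}

Let $m\in\M$, and note that $s_\tau=n_\tau+\eps_\tau m_{\tau'}$. Define units $b_{\tau'}$ by $\Delta^\tau=b_{\tau'}\Delta$. For $\tau\in B$ we have
\[
[n_\tau]_{\lambda+m_{\tau'}}\,[n_\tau+k_\tau-N]_{\lambda+m_{\tau'}}
=\frac{G_\tau(n_\tau)}{G_\tau(s_\tau)}\,[s_\tau]_\lambda\,[s_\tau+k_\tau-N]_\lambda .
\]
Call a tuple $(e_\tau)$ \emph{polynomial} if $\nu(e_\tau)\leq m_\tau$ for every $\tau$. For these tuples, the products $\prod_\tau\Delta^{m_\tau}e_\tau$ form a homogeneous basis of the polynomial ring. The identity above gives
\[
A_n\Bigl(\prod_\tau\Delta^{m_\tau}e_\tau\Bigr)=b^m\gamma(m)\prod_\tau\Delta^{s_\tau}B_{m_\tau}(e_{\tau'}),
\]
where the factor with index $\tau$ is a function of $\xi_\tau$. By Theorem \ref{thm:trace} and the definitions (b)--(d), the polynomial tuples therefore contribute exactly $c(n)/(b^m\gamma(m))$ to \eqref{eq:L}.

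We now examine the other tuples. The element $\Delta^{s_\tau}B_{m_\tau}(e_{\tau'})$ is a polynomial in each of the following cases.
\begin{itemize}
\item $\tau\in B$. Since $s_\tau\geq0$, the multiplier in (a) is finite, and it vanishes if $\lambda_1>s_\tau$.
\item $\tau\notin B$ and $\nu(e_{\tau'})\leq m_{\tau'}$. Here we use $s_\tau\geq m_{\tau'}$.
\end{itemize}
The operators $\partial^a\xi^i$, $\Psi$ and $\Theta$ preserve polynomials. So in both cases, $T_\tau(e_{\tau'},e_\tau)$ vanishes at $m$ whenever $\nu(e_\tau)>m_\tau$.

Suppose that a term of \eqref{eq:L} is nonzero at $m$, and that $\nu(e_\tau)>m_\tau$ for some $\tau$. We have just shown that $\tau\notin B$ and $\nu(e_{\tau'})>m_{\tau'}$. Going backwards around the cycle of $\tau$, we find that it has no break. The cycle is thus ordinary, and $V>\mu(m)$. By \eqref{eq:term},
\[
\left|\frac{c(n)}{b^m\gamma(m)}-L^\circ(m)\right|_p\leq p^{Ch-\kappa\mu(m)}\qquad(m\in\M\cap X_h).
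\]

Undoing the rescaling in Lemma \ref{lem:period} changes only the units $b_\tau$ and a constant factor. Write each $b_\tau$ as a root of unity times a principal unit $\langle b_\tau\rangle$, and let $Q$ kill these roots of unity. The function $\langle b\rangle^m$ is Lipschitz on $\Z_p^\Sigma$, and it equals $b^m$ on $Q\Z^\Sigma$. Taking $L_p(m)=\langle b\rangle^mL^\circ(m)$ proves (ii).

For (iii), note that $0\in\M$ and $\gamma(0)=1$. It is therefore enough to show that the given $m$ lies in an $X_h$ with $h$ bounded. Let $\tau\in B$ and $j\geq1$. If $p^e\nmid2r_\tau+j$, then $|2s_\tau+j|_p=|2r_\tau+j|_p\geq1/(Cj)$. Otherwise $p^e\leq Cj$, so $0<2s_\tau+j\leq Cj^2$, and $|2s_\tau+j|_p\geq1/(Cj^2)$.\hfill$\square$

\section{Congruences for $L$-values}\label{sec:L}
\subsection{Taylor coefficients of Eisenstein series}

We use the doubling method \cite{GPSR}. Let $p$ be as in Theorem \ref{thm:L}. By weak approximation, we can choose $\zeta$ satisfying the conditions of Section 1.1. The map \eqref{eq:split} identifies the group $\mathbf G=U(N,N)$ with the unitary group of $S^{-1}\oplus(-S^{-1})$, and it respects the lattices at $p$. So $\mathbf G$ contains $U\times U$.

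Let $\mathbf P$ be the stabilizer of the diagonal subspace. Since $S$ is definite, the maximal isotropic subspaces over $K$ are the row spaces of the matrices $(1\ \ g)$, with $g\in U(F)$. Thus the elements $(1,g)$ represent $\mathbf P(F)\backslash\mathbf G(F)$.

Let $\Phi$ be a smooth function on $\mathbf G(\A_f)$ such that $\Phi(\mathbf p\,\cdot)=\chi(\det d)^{-1}\Phi(\cdot)$ whenever $\mathbf p\in\mathbf P(\A_f)$ acts on the diagonal by the matrix $d$. Suppose that $\Phi$ is spherical at $p$, and write $\Phi(g)$ for $\Phi(1,g)$. Let $(c_g\ \ d_g)$ be the preimage of $(1\ \ g)$ under \eqref{eq:split}. The Siegel Eisenstein series of $\Phi$ is
\[
f_\Phi(z)=\sum_{g\in U(F)}\Phi(g)\prod_\tau\det\bigl(\tau(c_g)z_\tau+\tau(d_g)\bigr)^{-k}.
\]
Assume for now that $k>2N$. The series then converges absolutely, and it is a modular form of level prime to $p$.

In the coordinates \eqref{eq:taylor}, $(c_gz+d_g)(1-x)=1-gx$. So up to a constant,
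\[
\tilde f_\Phi=\sum_g\Phi(g)\prod_\tau\det(1-\tau(g)x_\tau)^{-k}.
\]
Let $q\in\bigotimes_\tau\QQ_{\lambda_\tau}$. By \eqref{eq:cauchy}, up to a nonzero constant independent of $n$, the coefficient $c(n)$ of $f_\Phi$ is
\begin{equation}\label{eq:eis}
\prod_\tau\frac{\prod_j\Gamma(k+n_\tau+\lambda_{\tau,j}-j+1)}{(2\pi i\Omega_\tau^2)^{Nn_\tau}}
\ \sum_{g\in U(F)}\Phi(g)\,q(g^T)\prod_\tau\tau(\det g)^{n_\tau}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:L}}

Choose a nonzero $\phi\in\pi$ fixed by an open compact subgroup $\mathcal K=\prod\mathcal K_v$, with $\mathcal K_v=U(\mathcal O_v)$ for $v\notin T$. Take $\Phi=\prod\Phi_v$ as follows. For $v\in T$, it is supported on the open orbit, and its restriction to $U(F_v)$ is the characteristic function of $\mathcal K_v$. For $v\notin T$, it is the spherical section, so that $\Phi_v(a^{-1}b)=\chi_v(\det a)$ for coprime integral matrices $a,b$.

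For $v\notin T$, the unramified doubling identity (\cite{GPSR}, \cite[Theorem 3.1]{Li}) says that $\int\Phi_v(g)\pi_v(g)^{-1}dg$ acts on the spherical vector by
\[
L_v\Bigl(\frac{1-N}2,\pi\times\chi\Bigr)\Big/\prod_{j=0}^{N-1}L_v\bigl(-j,\chi|_F\,\eta^j\bigr),
\]
where $\eta$ is the quadratic character of $K/F$. Apply this to $\phi_n=\phi\cdot(\psi_n\circ\det)$. The denominator does not depend on $n$, so
\begin{equation}\label{eq:doubling}
\int_{U(\A_f)}\Phi(g)\,\phi_n(g_1g^{-1})\,dg=C_0\,L^T\Bigl(\frac{1-N}2,\pi\times\chi_n\Bigr)\,\phi_n(g_1),
\end{equation}
for any $g_1$, with a constant $C_0\neq0$.

By weak approximation, $U(F)\backslash U(\A_f)/\mathcal K$ has representatives $g_1,\dots,g_d$ which are trivial at $p$. After renumbering, and translating $\phi$ at infinity, we may assume that $\phi(g_1)\neq0$. Write $g_\infty$ for the image of $g\in U(F)$ at the infinite places. Unfolding the left side of \eqref{eq:doubling} gives a linear combination, with coefficients independent of $n$, of the sums
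\[
\psi_n(\det g_j)\sum_{g\in U(F)}\Phi(g_j^{-1}gg_1)\,\phi(g_\infty g_j)\prod_\tau\tau(\det g)^{n_\tau}.
\]

Here $g\mapsto\phi(g_\infty g_j)$ is a matrix coefficient of highest weight $\lambda$, so it has the form $q_j(g^T)$. Up to a constant, $g\mapsto\Phi(g_j^{-1}gg_1)$ is the restriction of the right translate of $\Phi$ by $(g_j,g_1)$, which is still spherical at $p$. Comparing with \eqref{eq:eis}, we find that for $m$ in a subgroup of finite index,
\begin{equation}\label{eq:comb}
\Lambda(m)=\sum_{j=1}^dC_j\,\psi_{Hm}\bigl(\det(g_jg_1^{-1})\bigr)\,c_j(Hm).
\end{equation}
The $C_j$ are constants, and each $c_j$ is a sequence to which Theorem \ref{thm:main} applies.

Modulo the maximal compact subgroup of $U(1)(\A_f)$, a power of $\det(g_jg_1^{-1})$ is a $p$-unit in $U(1)(F)$. So each factor $\psi_{Hm}(\cdot)$ in \eqref{eq:comb} is a character of $m$ with values in the $p$-adic units. As in Section \ref{sec:ii}, it agrees on some $Q\Z^\Sigma$ with a Lipschitz function on $\Z_p^\Sigma$. This proves the theorem for $k>2N$.

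For $N\leq k\leq2N$, use Hecke's convergence factor. Replace $\chi$ by $\chi|\cdot|^t$, and multiply each $\det(cz+d)^{-k}$ by $|\det(cz+d)|^{-2t}\det((z-z^*)/2i)^t$. For large $\operatorname{Re}t$, the holomorphic derivatives at $x=0$ are computed from $\det(1-gx)^{-k-t}$. So \eqref{eq:eis} and \eqref{eq:comb} hold with $k+t$ in the Gamma functions.

By \cite[Theorem 7.1]{Shimura}, if $k\geq N$ and $(F,k)\neq(\Q,N+1)$, these Eisenstein series are regular at $t=0$, and their values there are holomorphic modular forms. The product $\prod_jL^T(2t-j,\chi|_F\eta^j)$ is also regular and nonzero at $t=0$. Indeed, its factors are values at $k-j\geq1$ of $L$-functions of characters of finite order, and the character is totally odd when $k-j=1$. So \eqref{eq:comb} continues to $t=0$, and the proof ends as before.\hfill$\square$

\subsection{Closing remarks}

\emph{The function $L_p$ is unique.} Let $x\in X_h$ lie in the closure of $Q\Z^\Sigma$. Choose $m\in\M\cap Q\Z^\Sigma$ with $m\equiv x\pmod{p^e}$ and $p^e\leq m_\tau\leq Cp^e$. As in the proof of (iii), $m\in X_{h+C}$. So $L_p(x)$ is the limit of $c(n)/\gamma(m)$ as $e\to\infty$.

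\emph{The factor $\gamma$ accounts for the divisibility.} Any $m\in\M$ lies in an $X_h$ with $h=O(\log(2+|m|))$. So for $m\in\M\cap Q\Z^\Sigma$, Theorem \ref{thm:main} and \eqref{eq:legendre} give
\[
\omega_p(c(n))\geq\frac{2N}{p-1}\sum_{\tau\in B}m_{\tau'}-O(\log(2+|m|)).
\]
This is the general form of the vanishing found in \cite{Scherer,KM}. If no cycle is ordinary and $c(r)\neq0$, then the weights in (iii) satisfy the exact formula $\omega_p(c(n))=\omega_p(\gamma(m))+\omega_p(c(r))$ for large $e$.

\emph{The sets $X_h$ are needed.} Suppose that no cycle is ordinary. Let $m^0\in\Z^\Sigma$ have $n^0=r+Hm^0\geq0$ and $c(n^0)\neq0$, but $s^0_\tau<0$ for some break $\tau$. Put $m=m^0+Qp^e(1,\dots,1)$ and $x=Qp^{e+1}$. Applying (iii) with $n^0$ in place of $r$, we get
\[
\frac{c(n)}{\gamma(m)}\prod_{\tau\in B}\frac{G_\tau(n^0_\tau+x)}{G_\tau(s^0_\tau+x)}\longrightarrow c(n^0)\qquad(e\to\infty).
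\]
The product is a rational function of $x$ which vanishes at $x=0$, so $c(n)/\gamma(m)$ is unbounded. For a cycle made of two breaks and $r=0$, one can take $m^0=(p,-1)$ as soon as $c(p^2-1,0)\neq0$. Thus the Taylor coefficients outside the range $\M$ appear as the leading coefficients at poles.

It would be interesting to know the arithmetic meaning of the values of $L_p$ at negative $n$. At split primes, such values are Abel--Jacobi images of Heegner cycles \cite{BDP}.

\begin{thebibliography}{99}\small
\bibitem{Amice} Y. Amice, Interpolation $p$-adique, \emph{Bull. Soc. Math. France} 92 (1964).
\bibitem{AI} F. Andreatta and A. Iovita, Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field, arXiv:1905.00792.
\bibitem{BCW} H. Bass, E. Connell and D. Wright, The Jacobian conjecture: reduction of degree and formal expansion of the inverse, \emph{Bull. Amer. Math. Soc.} 7 (1982).
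\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, Generalized Heegner cycles and $p$-adic Rankin $L$-series, \emph{Duke Math. J.} 162 (2013).
\bibitem{Boyarsky} M. Boyarsky, $p$-adic gamma functions and Dwork cohomology, \emph{Trans. Amer. Math. Soc.} 257 (1980).
\bibitem{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes, arXiv:2608.06879.
\bibitem{Dwork} B. Dwork, On the rationality of the zeta function of an algebraic variety, \emph{Amer. J. Math.} 82 (1960).
\bibitem{EHLS} E. Eischen, M. Harris, J. Li and C. Skinner, $p$-adic $L$-functions for unitary groups, \emph{Forum Math. Pi} 8 (2020).
\bibitem{Faltings} G. Faltings, Integral crystalline cohomology over very ramified valuation rings, \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{FW} Y. Fan and X. Wan, $p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem, arXiv:2304.09806.
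\bibitem{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on Symmetric Cones}, Oxford, 1994.
\bibitem{GPSR} S. Gelbart, I. Piatetski-Shapiro and S. Rallis, \emph{Explicit Constructions of Automorphic $L$-Functions}, Lecture Notes in Math. 1254, 1987.
\bibitem{GHH} A. Graham, P. van Hoften and S. Howe, $p$-adic Maass--Shimura operators on $\mu$-ordinary Igusa varieties, arXiv:2607.07427.
\bibitem{GMR} P. Guerzhoy, M. Mertens and L. Rolen, Periodicities for Taylor coefficients of half-integral weight modular forms, \emph{Pacific J. Math.} 307 (2020).
\bibitem{GH} M. Hopkins and B. Gross, Equivariant vector bundles on the Lubin--Tate moduli space, \emph{Contemp. Math.} 158 (1994).
\bibitem{Katz} N. Katz, $p$-adic $L$-functions for CM fields, \emph{Invent. Math.} 49 (1978).
\bibitem{KS} G. Kings and J. Sprang, $p$-adic $L$-functions for Hecke characters of totally imaginary fields, arXiv:2603.15446.
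\bibitem{Kisin} M. Kisin, Integral models for Shimura varieties of abelian type, \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{KM} C. Krattenthaler and T. W. M\"uller, The congruence properties of Romik's sequence of Taylor coefficients of Jacobi's theta function $\theta_3$, arXiv:2304.11471.
\bibitem{Kriz} D. Kriz, A new $p$-adic Maass--Shimura operator and supersingular Rankin--Selberg $p$-adic $L$-functions, arXiv:1805.03605.
\bibitem{LS} H. Larson and G. Smith, Congruence properties of Taylor coefficients of modular forms, arXiv:1406.2999.
\bibitem{Li} J.-S. Li, Non-vanishing theorems for the cohomology of certain arithmetic quotients, \emph{J. reine angew. Math.} 428 (1992).
\bibitem{Morita} Y. Morita, A $p$-adic analogue of the $\Gamma$-function, \emph{J. Fac. Sci. Univ. Tokyo} 22 (1975).
\bibitem{Romik} D. Romik, The Taylor coefficients of the Jacobi theta constant $\theta_3$, \emph{Ramanujan J.} 52 (2020).
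\bibitem{Scherer} R. Scherer, Congruences modulo primes of the Romik sequence related to the Taylor expansion of the Jacobi theta constant $\theta_3$, arXiv:1904.04509.
\bibitem{Shimura} G. Shimura, On Eisenstein series, \emph{Duke Math. J.} 50 (1983).
\bibitem{ShimuraBook} G. Shimura, \emph{Arithmeticity in the Theory of Automorphic Forms}, Amer. Math. Soc., 2000.
\end{thebibliography}

\end{document}
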